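\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\prox}{\mathbf{prox}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\KL}{\operatorname{KL}}

\title{The communication complexity of minimizing the sum of three functions with a linear operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how much information must be exchanged to minimize $f(x)+g(x)+h(Ax)$ over $\R^d$ when the three convex terms are held by different parties. Suppose that $\nabla f$ is $L$-Lipschitz, the domain of $g$ has radius $R$, $h$ is $M$-Lipschitz, and $\|A\|\le\Lambda$. Let $N_\varepsilon=\sqrt{LR^2/\varepsilon}+\Lambda MR/\varepsilon$. We give a deterministic primal-dual splitting that reaches accuracy $\varepsilon$ with $O(dN_\varepsilon)$ bits in total. We prove that every protocol needs $\Omega(dN_\varepsilon)$ bits once $d$ exceeds a fixed power of $N_\varepsilon$. The lower bound assumes no oracle model and no span condition: the parties may randomize, interact without limit, and compute anything from their own functions. The lower bounds previously known to us in this generality are of order $d\log(1/\varepsilon)$ and go back to Tsitsiklis and Luo in 1987. We also show that halving the error for a sum of two quadratics with condition number $\kappa$ takes $\Omega(d\sqrt\kappa)$ bits in high dimension.

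\medskip
\noindent{\bf Keywords:} primal-dual $\cdot$ three-operator splitting $\cdot$ communication complexity $\cdot$ lower bound $\cdot$ random unitary matrix
\end{abstract}

\section{Introduction}

We study the convex problem
\begin{equation}\label{problem}
\Phi^*=\min_{x\in\R^d}\ \Phi(x),\qquad \Phi(x)=f(x)+g(x)+h(Ax),
\end{equation}
under the following assumption. The positive constants $L,R,M,\Lambda$ in it are known to everyone.

\begin{assumption}\label{assum}
The function $f$ is convex with an $L$-Lipschitz gradient, and $\|\nabla f(0)\|\le LR$. The function $g$ is proper, closed and convex, and its domain lies in $\{x:\|x\|\le R\}$. The function $h$ is convex and $M$-Lipschitz, and $A$ is a matrix with $\|A\|\le\Lambda$.
\end{assumption}

A splitting method never works with two of these terms at once. It can be run by three parties who hold $f$, $g$, and the pair $(h,A)$, and who pass vectors to each other. In many applications the parties really are separate.

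{\bf Regularized regression with remote data:} In the fused lasso, $f$ is a loss that depends on the data, while $g$ and $h\circ A$ are penalties. The data need not be stored where the penalties are.

{\bf Learning on two machines:} Each machine holds the empirical loss of its own sample, and the goal is to minimize the sum of the two losses.

{\bf Linear systems:} If both terms are quadratic, the task is to solve $(B_1+B_2)x=b$, where each party holds one positive definite matrix.

Chambolle--Pock \cite{CP}, Condat--V\~u \cite{Condat,Vu} and Yan's PD3O \cite{Yan} solve \eqref{problem} with gradients of $f$, proximal mappings of $g$ and $h^*$, and products with $A$ and $A^\top$. The paper \cite{Yan} compares such methods by their stepsizes and their cost per iteration, and it ends with the question of acceleration. Accelerated primal-dual methods reach accuracy $\varepsilon$ in a number of iterations of order
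\[
N_\varepsilon:=\sqrt{\frac{LR^2}{\varepsilon}}+\frac{\Lambda MR}{\varepsilon};
\]
see \cite{CLO}, and \cite{CSR,SCR} for recent work. This order is optimal for methods that use only such oracles \cite{WS,OX}.

Those lower bounds do not say whether splitting itself can be done better. A party knows its whole function. It could send a preconditioner, a sketch, or a nonlinear summary that no gradient or proximal step would produce. The model that allows all of this is due to Tsitsiklis and Luo \cite{TL}.

In a \emph{protocol}, the parties write bits on a common board. The board and a public random string determine who writes next. Each bit is an arbitrary measurable function of the writer's data, the board, and the random string. At the end a designated party outputs a point $\hat x$. The \emph{cost} is the largest number of bits written. Let $\mathsf{C}(\varepsilon)$ be the least cost of a protocol that achieves $\Phi(\hat x)-\Phi^*\le\varepsilon$ with probability at least $2/3$ on every instance satisfying Assumption~\ref{assum}.

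\begin{theorem}[optimal communication]\label{thm:main}
There are universal constants $c,C>0$ such that
\[
c\,dN_\varepsilon\ \le\ \mathsf{C}(\varepsilon)\ \le\ C\,dN_\varepsilon
\qquad\text{whenever }\ C\le N_\varepsilon\le d^{1/24}.
\]
The upper bound holds for all $d$ and all $N_\varepsilon\ge1$, and a deterministic protocol attains it.
\end{theorem}

With $\Theta_t=t(t+1)/2$, the protocol in the upper bound performs the iteration
\begin{subequations}\label{iter}
\begin{align}
u^t&=\nabla f(\widetilde X^t/\Theta_t),\\
s^t&=\prox_{\delta t h^*}\big(s^{t-1}+\delta A(\widetilde X^t-\widetilde X^{t-1})\big),\label{iter:s}\\
x^t&=\prox_{\gamma t g}\big(x^{t-1}-\gamma(\widehat Z^t-\widehat Z^{t-1})\big).\label{iter:x}
\end{align}
\end{subequations}
Here $\widetilde X^t$ is a public prediction of $X^t=\sum_{\tau\le t}\tau x^\tau$, and $\widehat Z^t$ is a public rounding of $Z^t=\sum_{\tau\le t}\tau(u^\tau+A^\top s^\tau)$. Section~\ref{sec:alg} defines both.

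Our contributions are the following.
\begin{itemize}
\item We prove that every protocol needs $\Omega(dN_\varepsilon)$ bits in high dimension. This is the main result. It holds already for two parties and $A=I$.
\item We show that \eqref{iter} needs only $O(1)$ bits per coordinate and iteration on average. The two bounds therefore match without logarithmic factors.
\item We deduce that the sum of two Lipschitz convex functions cannot be minimized with $d\cdot\operatorname{polylog}(d/\varepsilon)$ bits, and that two quadratics with condition number $\kappa$ require $\Omega(d\sqrt\kappa)$ bits in high dimension.
\end{itemize}

Section~\ref{sec:compare} relates these results to earlier work. Section~\ref{sec:alg} analyzes the algorithm, Section~\ref{sec:lower} proves the lower bound, and Section~\ref{sec:end} states what remains open.

\section{Connections to existing algorithms and lower bounds}\label{sec:compare}

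\subsection{Related algorithms}

{\bf Accelerated primal-dual methods}: If the messages are exact, then $\widetilde X^t=X^{t-1}+tx^{t-1}$ and $\widehat Z^t=Z^t$. In that case \eqref{iter} is a form of the method of Chen, Lan and Ouyang \cite{CLO}. If also $f=0$ and the weights $t$ are replaced by $1$, it is Chambolle--Pock, which is the case $f=0$ of PD3O. Each iteration makes the same oracle calls as an iteration of PD3O.

{\bf Quantized methods}: Rounding a running sum instead of its increments is error feedback \cite{Seide}. Coding the difference from a prediction is also a known idea; see \cite{LKH}. Our algorithm combines the two so that the predictor of the code is also the extrapolation step of the method.

\subsection{Comparison with existing lower bounds}

{\bf Oracle and span models}: The bounds in \cite{WS,OX,BHSW} restrict how the functions or matrices are accessed. Arjevani and Shamir \cite{AS} count communication rounds. Their multi-round bounds assume that the iterates obey a span condition.

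{\bf Unrestricted protocols}: Tsitsiklis and Luo \cite{TL} proved a lower bound of order $d\log(1/\varepsilon)$. They also gave a protocol whose cost is $d^2$ times logarithmic factors. Korhonen and Alistarh \cite{KA} obtained bounds of the former type for randomized protocols on many machines. Linear systems, regression and linear programs with integer data are treated in \cite{VWW,Ghadiri}. We know of no earlier lower bound that exceeds $d$ by more than logarithmic factors when the additive error $\varepsilon$ is an inverse polynomial in $d$. Table~\ref{tab} summarizes the comparison.

\begin{table}[ht]
\centering
\begin{tabular}{|l|l|l|}\hline
 & methods covered & order of the lower bound\\\hline
\cite{WS,OX} & gradient, proximal and matrix-vector oracles & $N_\varepsilon$ calls\\\hline
\cite{AS} & methods with a span condition & $N_\varepsilon$ rounds\\\hline
\cite{TL,KA} & unrestricted protocols & $d\log(1/\varepsilon)$ bits\\\hline
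Theorem~\ref{thm:main} & unrestricted protocols & $dN_\varepsilon$ bits\\\hline
\end{tabular}
\caption{Lower bounds for splitting in high dimension.}\label{tab}
\end{table}

{\bf Techniques}: We average a signed test function over the rectangles of a protocol, in the spirit of the smooth rectangle bound \cite{JK,CR}. Lemma~\ref{lem:reveal} is modeled on conditioning arguments that remove correlations \cite{RT} and on density restoration in lifting theorems \cite{GPW}. Lemma~\ref{lem:grad} uses a Schwinger--Dyson identity; see \cite{CGM}.

\section{The proposed primal-dual algorithm}\label{sec:alg}

\subsection{Notation and the code}

Suppose that a party learns vectors $w^1,w^2,\ldots\in\R^d$ one at a time, and let $w^0=0$. Fix public accuracies $0<\rho_1\le\rho_2\le\cdots$. Put $W^t=\sum_{\tau\le t}\tau w^\tau$, and let $\widehat W^t$ be a nearest point to $W^t$ in the grid $(\rho_t/\sqrt d)\mathbb Z^d$. Thus $\|\widehat W^t-W^t\|\le\rho_t$. With $\widehat W^0=0$, define the predictions
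\[
\widetilde W^0=\widetilde W^1=0,\qquad
\widetilde W^t=\widehat W^{t-1}+\tfrac{t}{t-1}\big(\widehat W^{t-1}-\widehat W^{t-2}\big)\quad(t\ge2).
\]

\begin{lemma}\label{lem:code}
We have $\|W^t-\widetilde W^t\|\le t\|w^t-w^{t-1}\|+5\rho_t$. Once the earlier roundings are public, $\widehat W^t$ can be published with at most $d\,(9+t\|w^t-w^{t-1}\|/\rho_t)$ bits.
\end{lemma}

\begin{proof}
Without rounding, the prediction would be $W^{t-1}+tw^{t-1}=W^t-t(w^t-w^{t-1})$. Rounding changes it by at most $5\rho_t$.

Round $\widetilde W^t$ to the current grid. In grid units, the result differs from $\widehat W^t$ by an integer vector $v$ with
$\|v\|\le\sqrt d\,(7+t\|w^t-w^{t-1}\|/\rho_t)$. Write each entry of $v$ in unary, with a sign bit and a stop bit. This takes $\|v\|_1+2d\le\sqrt d\|v\|+2d$ bits.
\end{proof}

Fix the number of iterations $N$ and set
\[
\Gamma=L+\frac{N\Lambda M}{R},\qquad \gamma=\frac1{16\Gamma},\qquad \delta=\frac{M}{N\Lambda R},\qquad x^0=0,\qquad s^0=0.
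\]
The holder of $g$ applies the code to $(x^t)$ with $\rho_t=tR/(5\sqrt N)$, and $\widetilde X^t$ is the prediction for this sequence. The other two parties apply the code to $(u^t)$ and $(A^\top s^t)$, both with $\rho_t=\Gamma R/\sqrt N$. The sum of their two roundings is $\widehat Z^t$. Let $\bar x^t=X^t/\Theta_t$. The holder of $g$ outputs $\bar x^N$.

\subsection{Convergence and the number of bits}

\begin{lemma}[fundamental inequality]\label{lem:fund}
Under Assumption~\ref{assum}, the iteration \eqref{iter} satisfies
\begin{multline*}
\Theta_N\big(\Phi(\bar x^N)-\Phi^*\big)+2\Gamma\sum_{t=1}^N\|x^t-x^{t-1}\|^2+\frac1{4\delta}\sum_{t=1}^N\|s^t-s^{t-1}\|^2\\
+\frac1{2L}\sum_{t=2}^N\Theta_{t-1}\|u^t-\nabla f(\bar x^{t-1})\|^2\le15\Gamma R^2.
\end{multline*}
\end{lemma}

\begin{proof}
Let $x$ be a minimizer and let $s\in\partial h(A\bar x^N)$. Then $\|x\|\le R$ and $\|s\|\le M$. The inequalities of Jensen and Fenchel give
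\begin{multline}\label{gap}
\Theta_N(\Phi(\bar x^N)-\Phi^*)\le\Theta_N(f(\bar x^N)-f(x))
+\sum_t t\big[g(x^t)-g(x)+\langle A^\top s^t,x^t-x\rangle\big]\\
+\sum_t t\big[h^*(s^t)-h^*(s)+\langle Ax^t,s-s^t\rangle\big].
\end{multline}
Put $e^t=X^t-\widetilde X^t$ and $\zeta^t=Z^t-\widehat Z^t$, with $e^0=\zeta^0=0$. By Lemma~\ref{lem:code} and the choice of the accuracies,
\begin{equation}\label{errors}
\|e^t\|^2\le2t^2\big(\|x^t-x^{t-1}\|^2+R^2/N\big),\qquad \|\zeta^t\|\le2\Gamma R/\sqrt N.
\end{equation}

Let $\ell_t$ be the linearization of $f$ at $\widetilde X^t/\Theta_t$. Smoothness and convexity give
\[
f(\bar x^t)\le\ell_t(\bar x^t)+\frac{L\|e^t\|^2}{2\Theta_t^2},\qquad
\ell_t(y)\le f(y)-\frac{\|\nabla f(y)-u^t\|^2}{2L}\quad\text{for all }y.
\]
Since $\Theta_t\ell_t(\bar x^t)=\Theta_{t-1}\ell_t(\bar x^{t-1})+t\ell_t(x^t)$, summing over $t$ yields
\begin{equation}\label{smooth}
\Theta_N(f(\bar x^N)-f(x))\le\sum_t\Big[t\langle u^t,x^t-x\rangle+\frac{L\|e^t\|^2}{t^2}\Big]
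-\sum_{t\ge2}\frac{\Theta_{t-1}}{2L}\|u^t-\nabla f(\bar x^{t-1})\|^2.
\end{equation}

The three-point inequality for \eqref{iter:x} gives
\[
\sum_t t\big[g(x^t)-g(x)+\langle u^t+A^\top s^t,x^t-x\rangle\big]
\le8\Gamma R^2-8\Gamma\sum_t\|x^t-x^{t-1}\|^2+\sum_t\langle\zeta^t-\zeta^{t-1},x^t-x\rangle.
\]
The last sum equals $\langle\zeta^N,x^N-x\rangle-\sum_{t<N}\langle\zeta^t,x^{t+1}-x^t\rangle$. By \eqref{errors} and Young's inequality, it is at most $\frac{17}4\Gamma R^2+4\Gamma\sum_t\|x^t-x^{t-1}\|^2$.

For the dual step, put $s^{N+1}=s$. The three-point inequality for \eqref{iter:s} and summation by parts bound the last sum in \eqref{gap} by
\[
\frac{M^2}{2\delta}-\sum_{t=1}^{N+1}\frac{\|s^t-s^{t-1}\|^2}{2\delta}+\sum_{t=1}^N\langle Ae^t,s^{t+1}-s^t\rangle
\le\frac{\Gamma R^2}2-\sum_{t=1}^{N}\frac{\|s^t-s^{t-1}\|^2}{4\delta}+\delta\Lambda^2\sum_{t=1}^N\|e^t\|^2.
\]
Finally, $L+\delta\Lambda^2N^2=\Gamma$, so \eqref{errors} gives
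\[
\sum_t(L/t^2+\delta\Lambda^2)\|e^t\|^2\le2\Gamma R^2+2\Gamma\sum_t\|x^t-x^{t-1}\|^2.
\]
Insert these estimates and \eqref{smooth} into \eqref{gap}.
\end{proof}

\begin{theorem}[rate and cost]\label{thm:upper}
Under Assumption~\ref{assum}, the protocol writes $O(dN)$ bits, and
\[
\Phi(\bar x^N)-\Phi^*\le30\Big(\frac{LR^2}{N^2}+\frac{\Lambda MR}{N}\Big).
\]
\end{theorem}

\begin{proof}
The error bound follows from Lemma~\ref{lem:fund} and $\Theta_N\ge N^2/2$.

For the cost, Lemma~\ref{lem:code} and the Cauchy--Schwarz inequality show that it is enough to prove
$\sum_t t^2\|w^t-w^{t-1}\|^2/\rho_t^2=O(N)$ for each of the three coded sequences. For $(x^t)$ this is immediate from Lemma~\ref{lem:fund}. For $(A^\top s^t)$, the same lemma gives
\[
\sum_t t^2\Lambda^2\|s^t-s^{t-1}\|^2\le60\,\delta\Lambda^2N^2\,\Gamma R^2\le60\,\Gamma^2R^2.
\]
For $(u^t)$, we have $\|u^1\|=\|\nabla f(0)\|\le\Gamma R$, and for $t\ge2$,
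\[
t\|u^t-u^{t-1}\|\le2\sqrt{\Theta_{t-1}}\,\|u^t-\nabla f(\bar x^{t-1})\|+\frac{2L\|e^{t-1}\|}{t-1}.
\]
By Lemma~\ref{lem:fund} and \eqref{errors}, the squares of these terms add up to $O(\Gamma^2R^2)$.
\end{proof}

Taking $N=\lceil60N_\varepsilon\rceil$ proves the upper bound in Theorem~\ref{thm:main}.

\section{The lower bound}\label{sec:lower}

\subsection{Notation and preliminaries}

For a matrix, $\|\cdot\|$ is the operator norm, $\|\cdot\|_F$ is the Frobenius norm, and $\re S=(S+S^*)/2$. A contraction is a matrix of norm at most $1$. Let $\lambda$ be Haar measure on the unitary group $\UU(k)$, and let $\KL$ denote relative entropy. The letters $c$ and $C$ stand for universal positive constants that may change from line to line.

The measure $\lambda$ satisfies a logarithmic Sobolev inequality with constant $O(1/k)$ \cite{MM}. This implies a transport inequality \cite{OV} and a Poincar\'e inequality. That is, there is a universal constant $C_0\ge1$ with the following properties.
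\begin{enumerate}
\item[(T)] For every probability measure $\mu$ on $\UU(k)$, there is a coupling of $U\sim\mu$ and $U_0\sim\lambda$ with $\E\|U-U_0\|_F^2\le C_0\KL(\mu\|\lambda)/k$.
\item[(P)] If $\varphi:\UU(k)\to\C$ is $a$-Lipschitz in the Frobenius norm, then its variance under $\lambda$ is at most $C_0a^2/k$.
\end{enumerate}
For $U_0\sim\lambda$ and fixed matrices $B,B'$, we also use
\begin{equation}\label{moments}
\E|\tr(BU_0)|^2=\|B\|_F^2/k,\qquad \E\|BU_0B'\|_F^2=\|B\|_F^2\|B'\|_F^2/k.
\end{equation}
Since $e^{i\theta}U_0\sim\lambda$, a product with unequal numbers of factors $U_0$ and $U_0^*$ has mean zero. We call this \emph{phase invariance}.

The core of the lower bound is a statement about two parties.

\begin{theorem}[finding a near-agreement]\label{thm:agree}
There are universal constants $c,J_0>0$ with the following property. Let $J\ge J_0$ and $k\ge J^{24}$ be integers. Alice holds $U$ and Bob holds $V$, where $U,V\sim\lambda$ are independent. Suppose that the board of a protocol determines a unit vector $x\in\C^k$ such that
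\begin{equation}\label{success}
\|Ux-Vx\|\le\frac1{2J}
\end{equation}
with probability at least $1/2$. Then the protocol has cost at least $c\,kJ$.
\end{theorem}

The proof uses the test polynomial
\[
p(w)=\sum_{j=2}^n(zw)^j,\qquad z=1-\frac1J,\qquad n=\lceil J\ln J\rceil.
\]
By phase invariance, $\E\tr p(V^*U)=0$. We will show that, after conditioning on the board, a vector satisfying \eqref{success} contributes at least $J/2$ to the mean of $\re\tr p(V^*U)$, while $Kk$ bits can lower this mean by only $O(K)+o(J)$. Section~\ref{sec:trace} proves the underlying inequality for a single matrix of small Frobenius norm. Section~\ref{sec:product} replaces $V^*U$ by such a matrix.

\subsection{A trace inequality}\label{sec:trace}

\begin{lemma}\label{lem:trace}
For every contraction $T$ on $\C^k$ and every unit vector $x$,
\[
\re\tr p(T)\ \ge\ \frac J2\,\mathbf 1\Big\{\|Tx-x\|\le\frac1{2J}\Big\}-2-23\|T\|_F^2.
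\]
\end{lemma}

\begin{proof}
For $\|S\|<1$, let $G(S)=\re(I-S)^{-1}$. The identity
\[
2G(S)-I=(I-S^*)^{-1}(I-S^*S)(I-S)^{-1}
\]
shows that $G(S)\succeq0$.

Take $S=zT$. Write $S=S_1+S_2$, where $S_1$ is the part of the singular value decomposition with singular values above $1/2$. Then $r:=\operatorname{rank}S_1\le4\|T\|_F^2$ and $\|S_2\|\le1/2$, so $G(S_2)\preceq2I$. By the resolvent identity, $G(S)-G(S_2)$ has rank at most $2r$.

Order the eigenvalues decreasingly. By Weyl's inequality, the $i$th eigenvalue of $G(S)$ is at least the $(i+2r)$th eigenvalue of $G(S_2)$. Applying this for $i\ge2$ gives
\[
\tr G(S)\ge\|G(S)\|+\tr G(S_2)-2(2r+1).
\]
Moreover,
\[
\tr G(S_2)=k+\re\tr S_2+\re\tr\big(S_2(I-S_2)^{-1}S_2\big)\ge k+\re\tr S-r-2\|T\|_F^2.
\]
Consequently,
\[
\re\tr\sum_{j\ge2}S^j=\tr G(S)-k-\re\tr S\ge\|G(S)\|-2-22\|T\|_F^2.
\]
The terms with $j>n$ contribute at most $Jz^n\|T\|_F^2\le\|T\|_F^2$ in absolute value.

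It remains to bound $\|G(S)\|$. We have $(I-S)x=x/J+z(x-Tx)$ and $\|(I-S)^{-1}\|\le J$. Hence $x^*G(S)x\ge J(1-J\|x-Tx\|)$, which is at least $J/2$ when $\|x-Tx\|\le1/(2J)$.
\end{proof}

\subsection{Traces under a product measure}\label{sec:product}

Throughout this subsection, $K\ge1$, the vector $x$ is a fixed unit vector, and $\ell$ is a positive integer with $n\ell\le k/2$. The matrices $U\sim\mu$ and $V\sim\nu$ are independent, and
\[
\KL(\mu\|\lambda)\le Kk,\qquad \KL(\nu\|\lambda)\le Kk.
\]
A \emph{word} is a map $\omega(U)=UB_1U\cdots B_{j-1}U$, where $1\le j\le n$ and the $B_i$ are contractions. The first lemma says that, once $U$ is revealed on a small subspace, the rest of $U$ has little effect on the mean of any word.

\begin{lemma}\label{lem:reveal}
There are a $\sigma$-algebra $\cF\subset\sigma(U)$ and an orthogonal projection $\Pi$ of rank at most $n\ell$ with $\Pi x=x$, such that $\Pi$ and $U\Pi$ are $\cF$-measurable and
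\[
\eta:=\sup_{\omega}\big\|\E[\omega(U)\mid\cF]-\omega(U\Pi)\big\|
\qquad\text{satisfies}\qquad \E\eta^2\le\frac{8C_0n^2K}{\ell}.
\]
\end{lemma}

\begin{proof}
We reveal the images under $U$ of adaptively chosen vectors, starting with $Ux$. At stage $i\ge0$, let $\cF_i$ be generated by the revealed images, and let $\Pi_i$ project onto the span of the chosen vectors. Define $\eta_i$ as in the statement.

To pass to the next stage, choose a word $\omega$ and unit vectors $a,b$ such that $\varphi(U)=b^*\omega(U)a$ satisfies
\[
\big|\E[\varphi(U)\mid\cF_i]-\varphi(U\Pi_i)\big|\ge\eta_i/2.
\]
A fixed countable dense family of choices makes this selection measurable. Then reveal, in turn, the images of $a$, $B_{j-1}Ua$, $B_{j-2}UB_{j-1}Ua$, and so on. This adds at most $n$ vectors, and their images determine $\varphi(U)$. In particular, $\operatorname{rank}\Pi_i\le1+ni\le n\ell$ for $i<\ell$.

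Let $\mu_i$ be the conditional law of $U$ given $\cF_i$. Let $\lambda_i$ be the uniform distribution on the unitary matrices that agree with $U$ on the range of $\Pi_i$. By invariance, $\lambda_i$ is the conditional law of a Haar matrix given the same adaptive observations. For $i<\ell$ it is an isometric copy of Haar measure on $\UU(k')$ for some $k'\ge k/2$.

Let $I_i$ be the relative entropy between the laws of the new observations under $\mu_i$ and under $\lambda_i$. The chain rule gives
\[
\sum_{i<\ell}\E I_i\le\KL(\mu\|\lambda)\le Kk.
\]
Let $\tilde\mu_i$ be obtained by drawing the new observations from $\mu_i$ and then drawing the matrix from $\lambda_{i+1}$. Then $\KL(\tilde\mu_i\|\lambda_i)=I_i$, and $\varphi$ has the same mean under $\tilde\mu_i$ as under $\mu_i$. Under $\lambda_i$ its mean is $\varphi(U\Pi_i)$, by phase invariance of the unrevealed part. Since $\varphi$ is $n$-Lipschitz, (T) gives $\eta_i^2/4\le2C_0n^2I_i/k$.

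Therefore $\sum_{i<\ell}\E\eta_i^2\le8C_0n^2K$, and one of these $\ell$ stages has the required property.
\end{proof}

\begin{lemma}\label{lem:grad}
Let $V_0\sim\lambda$ be independent of $U$. For $r\ge1$, the matrix $Y_r=\E[(UV_0^*)^rU\mid V_0]$ satisfies
\[
\E\|Y_r\|_F^2\le C(K^2+r^4)/k.
\]
\end{lemma}

\begin{proof}
Let $U'$ be an independent copy of $U$, and put $D=UU'^*$ and $Z=UV_0^*$. Given $(U,U')$, the matrix $Z$ is Haar distributed, and $V_0U'^*=Z^*D$. Hence
\[
\E\|Y_r\|_F^2=\E\,a_r(D),\qquad\text{where}\quad a_r(D)=\E_Z\tr\big[D(Z^*D)^rZ^r\big],\qquad a_0(D)=\tr D.
\]

Fix $D$. Haar measure is invariant under $Z\mapsto Ze^{\tau X}$ for skew-Hermitian $X$. So the derivative of $D(Z^*D)^rZ^r$ under the rule $Z\mapsto ZX$, $Z^*\mapsto-XZ^*$ has mean zero. By complex linearity, this holds for every matrix $X$. Take $X$ to be the matrix unit $E_{ab}$, multiply by $E_{ba}$, take the trace, and sum over $a,b$. Since $\sum_{a,b}\tr(E_{ba}BE_{ab}B')=\tr B\,\tr B'$, we obtain
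\[
\sum_{l=1}^r\E_Z\Big(\tr[D(Z^*D)^rZ^l]\,\tr Z^{r-l}\Big)
=\sum_{l=1}^r\E_Z\Big(\tr[D(Z^*D)^{l-1}]\,\tr[(Z^*D)^{r-l+1}Z^r]\Big).
\]
The term $l=r$ on the left is $ka_r$, and the term $l=1$ on the right is $a_{r-1}\tr D$. In each of the other $2r-2$ terms, both traces have mean zero by phase invariance. Both are $2r\sqrt k$-Lipschitz in $Z$, so the term is $O(r^2)$ by (P) and the Cauchy--Schwarz inequality. Thus $|ka_r-a_{r-1}\tr D|\le Cr^3$. Since $|\tr D|\le k$, induction gives
\[
|a_r(D)|\le\big(|\tr D|^2+Cr^4\big)/k.
\]

By (T), write $U=U_0+\Delta$ and $U'=U_0'+\Delta'$ with independent couplings and $\E\|\Delta\|_F^2=\E\|\Delta'\|_F^2\le C_0K$. Expand $\tr D$ into four terms. Three of them contain a Haar factor that is independent of the other factor, so they have second moment $O(1)$ by \eqref{moments}. The fourth is $\tr(\Delta\Delta'^*)$, whose second moment is at most $(C_0K)^2$. Hence $\E|\tr D|^2\le CK^2$.
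\end{proof}

\begin{lemma}[fundamental estimate]\label{lem:compress}
Let $\Pi$ be given by Lemma~\ref{lem:reveal}, and let $T=\Pi V^*U\Pi$. Then
\begin{equation}\label{frob}
\E\|T\|_F^2\le2C_0K+2n^2\ell^2/k,
\end{equation}
and, for $2\le j\le n$,
\begin{equation}\label{compare}
\big|\E\tr(V^*U)^j-\E\tr T^j\big|\le C\Big(\frac{n^3K^{3/2}}{\sqrt\ell}+\frac{n\sqrt K\,(K+n^2+n\ell)}{\sqrt k}\Big).
\end{equation}
\end{lemma}

\begin{proof}
By (T), write $V^*=V_0^*+\Delta$, where $V_0\sim\lambda$, $\E\|\Delta\|_F^2\le C_0K$, and the pair $(V_0,\Delta)$ is independent of $U$. Then $\|T\|_F\le\|\Pi V_0^*U\Pi\|_F+\|\Delta\|_F$, and \eqref{frob} follows from \eqref{moments}.

Consider the $\cF$-measurable polynomial
\[
\psi(B)=\E[\tr(UB)^j\mid\cF]-\tr(U\Pi B)^j.
\]
The left side of \eqref{compare} is $|\E\psi(V^*)|$, and $\E\psi(V_0^*)=0$ by phase invariance. We expand $\psi$ around $V_0^*$ along the segment to $V^*$. This segment consists of contractions.

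{\bf First-order term}: After averaging over $\cF$, the derivative of $\psi$ at $V_0^*$ in the direction $\Delta$ is
\[
j\tr\Big(\Delta\,\big(Y_{j-1}-\E[(U\Pi V_0^*)^{j-1}U\Pi\mid V_0]\big)\Big).
\]
Because $j\ge2$, we have $\|(U\Pi V_0^*)^{j-1}U\Pi\|_F\le\|\Pi V_0^*U\Pi\|_F$. The latter has second moment at most $n^2\ell^2/k$. By Lemma~\ref{lem:grad} and the Cauchy--Schwarz inequality, the mean of the first-order term is at most $Cn\sqrt K(K+n^2+n\ell)/\sqrt k$ in absolute value.

{\bf Remainder}: Fix a contraction $B$, and let
\[
\omega_\Delta(U)=\sum_{l=0}^{j-2}U(BU)^l\,\Delta\,U(BU)^{j-2-l},\qquad
\cH(\Delta)=\E[\omega_\Delta(U)\mid\cF]-\omega_\Delta(U\Pi).
\]
In these two formulas $\Delta$ is an arbitrary fixed matrix. The second derivative of $\psi$ at $B$ is the symmetric bilinear form $j\tr(\Delta_1\cH(\Delta_2))$.

If $\Delta$ is a contraction, then $\omega_\Delta$ is a sum of $j-1$ words. Therefore $\|\cH(\Delta)\|\le n\eta\|\Delta\|$ for all $\Delta$. By symmetry of the form, the adjoint of $\cH$ for the Frobenius inner product is $\cH^\dagger(\Delta)=\cH(\Delta^*)^*$, and it obeys the same bound. So every eigenvalue of $\cH^\dagger\cH$ is at most $n^2\eta^2$. This means that
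\[
\|\cH(\Delta)\|_F\le n\eta\|\Delta\|_F.
\]
The Taylor remainder is thus at most $n^2\eta\|\Delta\|_F^2/2$ in absolute value. In our coupling, $\eta$ and $\Delta$ are independent. By Lemma~\ref{lem:reveal}, the mean of this bound is at most $Cn^3K^{3/2}/\sqrt\ell$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:agree}}

By fixing the random string, we may assume that the protocol is deterministic. Let $m$ be its cost and put $K=1+m/k$. We may assume $K\le J$, since otherwise the claim holds. Take $\ell=\lceil J^{37/4}\rceil$. Below, $o(\cdot)$ refers to $J\to\infty$, uniformly in $k\ge J^{24}$ and $K\le J$.

With these choices, $n\ell\le k/2$ for large $J$ and $n^2\ell^2/k=o(1)$. The two terms on the right of \eqref{compare} are $O(J^{-1/8}\ln^3J)$ and $O(J^{-1/4}\ln^2J)$.

There are at most $2^m$ possible transcripts. The inputs that produce a given transcript $\pi$ form a product set $\mathcal A\times\mathcal B$. Call $\pi$ \emph{large} if $\lambda(\mathcal A)\lambda(\mathcal B)\ge e^{-Kk}$. The other transcripts have total probability at most $2^me^{-Kk}\le e^{-k}$.

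Condition on a large $\pi$. Then $U$ and $V$ are still independent, and the output $x$ is fixed. The two conditional laws have relative entropies $\ln(1/\lambda(\mathcal A))\le Kk$ and $\ln(1/\lambda(\mathcal B))\le Kk$. So Lemma~\ref{lem:compress} applies. Since $\sum_jz^j\le J$, it gives
\[
\E[\re\tr p(V^*U)\mid\pi]\ge\E[\re\tr p(T)\mid\pi]-o(J).
\]
Because $\Pi x=x$, we have $\|Tx-x\|\le\|Ux-Vx\|$. Lemma~\ref{lem:trace} and \eqref{frob} then give
\[
\E[\re\tr p(V^*U)\mid\pi]\ge\frac J2\,\Pr\big[\text{\eqref{success} holds}\mid\pi\big]-46C_0K-o(J).
\]
On the remaining transcripts we use $|\tr p(V^*U)|\le kJ$. Averaging over all transcripts, we get
\[
0=\E\re\tr p(V^*U)\ge\frac J4-46C_0K-o(J).
\]
Hence $K\ge J/(200C_0)$ for large $J$, and $m=k(K-1)\ge c\,kJ$. \qed

\subsection{From near-agreement to convex minimization}

Let $k=\lfloor d/4\rfloor\ge J^{24}$ with $J$ large. Let $U,V\sim\lambda$ be independent, and let $b\in\C^k$ be the first coordinate vector. Put
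\[
\alpha=\frac1{96J},\qquad \theta=\sqrt{12\alpha},\qquad r(x)=\|Ux-Vx\|.
\]

\begin{lemma}\label{lem:event}
With probability $1-o(1)$, both of the following hold.
\begin{enumerate}
\item[(a)] There is $x_0$ with $\|x_0\|\le1$, $r(x_0)\le\alpha$ and $\theta\re(b^*x_0)\ge2\alpha$.
\item[(b)] Every $x$ with $r(x)\le\theta|b^*x|$ satisfies $r(x)\le\|x\|/(4J)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $W=V^*U$ is Haar distributed. For $0<a\le1$, let
\[
H_a=(2+a^2)I-W-W^*,\qquad \sigma(a)=b^*H_a^{-1}b.
\]
Then $x^*H_ax=r(x)^2+a^2\|x\|^2$. By invariance under conjugation and phase rotation,
\[
\E\sigma(a)=\frac1{2\pi}\int_0^{2\pi}\frac{d\phi}{2+a^2-2\cos\phi}=\frac1{a\sqrt{4+a^2}}.
\]
The function $\sigma(a)$ is $2a^{-4}$-Lipschitz in $W$. By (P), Chebyshev's inequality and $k\ge J^{24}$, with probability $1-o(1)$ we have $\sigma(\alpha)\ge1/(3\alpha)$ and $\sigma(24\alpha)\le1/(24\alpha)$.

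On this event, $x_0=\alpha H_\alpha^{-1}b/\sqrt{\sigma(\alpha)}$ satisfies $x_0^*H_\alpha x_0=\alpha^2$ and $b^*x_0\ge\sqrt{\alpha/3}$. This proves (a). For (b), the Cauchy--Schwarz inequality gives
\[
r(x)^2\le\theta^2|b^*x|^2\le\theta^2\sigma(24\alpha)\,x^*H_{24\alpha}x\le\tfrac12\big(r(x)^2+(24\alpha)^2\|x\|^2\big).
\]
Thus $r(x)\le24\alpha\|x\|=\|x\|/(4J)$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Write points of $\R^d$ as $w=(x,y,y')\in\C^k\times\C^k\times\R^{d-4k}$. Let $\iota$ be the indicator function of the ball of radius $2$, and take $A=I$. We use two families of instances and work on the event of Lemma~\ref{lem:event}.

{\bf Nonsmooth instance}: Let
\[
f=0,\qquad g(w)=\|y-Ux\|+\iota(w),\qquad h(w)=\|y-Vx\|-\theta\re(b^*x).
\]
Assumption~\ref{assum} holds with $R=M=2$ and $\Lambda=1$. The point $(x_0,Ux_0,0)$ shows that $\Phi^*\le-\alpha$. Also $\Phi(w)\ge r(x)-\theta|b^*x|$. So for $\varepsilon=\alpha/2$, every $\varepsilon$-solution has $x\ne0$ and $r(x)\le\theta|b^*x|$. Here $\Lambda MR/\varepsilon=768J$.

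{\bf Smooth instance}: Let $h=0$ and
\[
f(w)=2\|y-Ux\|^2+\frac{\alpha^2}8\|w\|^2-\alpha\theta\re(b^*x),\qquad
g(w)=2\|y-Vx\|^2+\frac{\alpha^2}8\|w\|^2+\iota(w).
\]
Assumption~\ref{assum} holds with $R=2$ and $L=9$. The point $(x_0,(Ux_0+Vx_0)/2,0)$ shows that $\Phi^*\le-\alpha^2/2$. Also $\Phi(w)\ge r(x)^2-\alpha\theta|b^*x|$. So for $\varepsilon=\alpha^2/4$, every $\varepsilon$-solution satisfies
\[
\alpha\,r(x)\le r(x)^2+\alpha^2/4\le\alpha\theta|b^*x|.
\]
Again $x\ne0$ and $r(x)\le\theta|b^*x|$. Here $\sqrt{LR^2/\varepsilon}=1152J$.

In both instances, one party knows $U$, one knows $V$, and the third has no private data. Alice and Bob can therefore simulate any protocol for the instance. By Lemma~\ref{lem:event}(b), an $\varepsilon$-solution gives $r(x/\|x\|)\le1/(4J)$. The party that holds the output now publishes a unit vector within distance $1/(8J)$ of $x/\|x\|$, chosen from a fixed net. This takes $O(k\ln J)$ bits, and the published vector satisfies \eqref{success}. The overall success probability is at least $2/3-o(1)\ge1/2$. By Theorem~\ref{thm:agree}, the original protocol has cost at least $c\,kJ-O(k\ln J)$, which is $\Omega(dJ)$ for large $J$.

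Now let $L,R,M,\Lambda,\varepsilon$ be given, with $C\le N_\varepsilon\le d^{1/24}$. Set $J=\lfloor N_\varepsilon/2304\rfloor$. Then $k\ge J^{24}$, and one of the two terms of $N_\varepsilon$ is at least $1152J$. Rescale the variable and the objective of the corresponding instance, taking $A=\Lambda I$. The result satisfies Assumption~\ref{assum} with the given constants, and the given $\varepsilon$ is at most the rescaled accuracy. Hence $\mathsf C(\varepsilon)\ge c\,dN_\varepsilon$.
\end{proof}

The same instances give two statements about the setting of \cite{TL}, in which two parties hold $f_1$ and $f_2$ and minimize $f_1+f_2$.

\begin{corollary}\label{cor}
The following bounds hold for protocols that succeed with probability at least $2/3$ on every instance.
\begin{enumerate}
\item[1)] Let $f_1,f_2$ range over the $1$-Lipschitz convex functions on the unit ball of $\R^d$. For $C\le1/\varepsilon\le d^{1/24}$, accuracy $\varepsilon$ requires $c\,d/\varepsilon$ bits. In particular, accuracy $d^{-1/24}$ requires $c\,d^{25/24}$ bits for large $d$.
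\item[2)] Let $f_1,f_2$ range over the quadratics on $\R^d$ with Hessians between $I$ and $\kappa I$. For $C\le\sqrt\kappa\le d^{1/24}$, finding a point whose objective error is at most half that of the origin requires $c\,d\sqrt\kappa$ bits.
\end{enumerate}
\end{corollary}

\begin{proof}
Part 1) is the nonsmooth instance after rescaling.

For part 2), drop $\iota$ from the smooth instance. Both Hessians lie between $(\alpha^2/4)I$ and $9I$, and the ratio of these bounds is $(576J)^2$. So we may take $J=\lfloor\sqrt\kappa/576\rfloor$ and rescale. We still have $\Phi(0)=0$ and $\Phi^*\le-\alpha^2/2$. Halving the error therefore forces $\Phi(w)\le-\alpha^2/4$, which is all that the preceding proof used.
\end{proof}

\section{Conclusion}\label{sec:end}

In high dimension, minimizing $f(x)+g(x)+h(Ax)$ with separately held terms takes $\Theta(dN_\varepsilon)$ bits. A primal-dual splitting with one gradient and two proximal mappings per iteration attains this cost. No other use of the three functions can save more than a constant factor in the worst case.

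We have not determined the complexity when $N_\varepsilon>d^{1/24}$. The exponent $24$ comes from the error terms in Lemma~\ref{lem:compress} and is not optimized. Extending the lower bound to $N_\varepsilon$ of order $d$ would match the $d^2$ protocol of Tsitsiklis and Luo up to logarithmic factors. It is also open whether the bound in part 2) of Corollary~\ref{cor} gains a factor $\log(1/\varepsilon)$ when the error must be reduced by a factor $\varepsilon$.

\end{document}
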